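\documentclass[12pt]{article}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sM}{\mathsf{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\SU}{SU}
\numberwithin{equation}{section}

\begin{document}

\title{Homogeneous Riemannian manifolds with singular continuous spectrum}
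\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\emph{} }
\footnotetext{\emph{2020 Mathematics Subject Classification.} 58J50, 22E30, 53C30, 47B36.}
\footnotetext{\emph{Key words and phrases.} Homogeneous manifold, solvable Lie group, singular continuous spectrum, Harper's operator, Cantor spectrum.}
\renewcommand{\thefootnote}{\arabic{footnote}}

\begin{abstract}
We construct a solvable Lie group with a left-invariant metric, and a simply connected homogeneous Riemannian manifold, whose Laplacians have singular continuous spectrum. The groups depend on a real parameter, and a distinguished part of the spectrum is absolutely continuous or singular continuous according to whether this parameter is rational or irrational. The analytic input is that, for every irrational flux, the spectrum of any small, symmetric, analytic perturbation of Harper's operator has Lebesgue measure zero.
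\end{abstract}

\section{Introduction}

There are two basic questions about the spectrum of the Laplacian on a non-compact Riemannian manifold: where it lies, and how it splits into an absolutely continuous, a pure point and a singular continuous part. This paper is about the second question for homogeneous manifolds.

Riemannian submersions are an effective tool for the first question. Polymerakis \cite{Po} compared the spectrum of a Riemannian principal bundle with that of a Schr\"odinger operator on its base. Extending a result of Peyerimhoff and Samiou \cite{PS}, he deduced that a connected, amenable Lie group $G$ with a left-invariant metric satisfies
\begin{equation}\label{bottom}
\lambda_0(G)=\frac14\max_{X\in\mathfrak g,\ \|X\|=1}(\tr(\ad X))^2 .
\end{equation}

The second question has been answered for particular classes. The spectrum is absolutely continuous on symmetric spaces of non-compact type, on certain nilpotent Lie groups \cite{FSO} and, by a theorem of Ballmann, Mukherjee and Polymerakis \cite{BMP}, on homogeneous Hadamard manifolds. Eigenvalues occur as well. They come, for instance, from the discrete series of $\mathrm{SL}(2,\R)$, or from Landau levels on the Heisenberg group with compact center (compare with \cite{KOS}). Complete manifolds with singular continuous spectrum were found by Simon \cite{Si} and by Jitomirskaya and Liu \cite{JL}. Their constructions use the freedom to modify the metric infinitely often along an end. A homogeneous metric is determined by finitely many numbers, and to our knowledge no homogeneous example has been found. Our main result is that such examples exist.

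\begin{theorem}\label{main}
There is a connected, solvable Lie group with a left-invariant metric whose Laplacian has non-empty singular continuous spectrum. There is also a simply connected homogeneous Riemannian manifold, diffeomorphic to $\R^8\times(S^3)^3$, with this property.
\end{theorem}

The examples are explicit. For $\theta>0$ we define in Section \ref{sec groups} a nine-dimensional solvable Lie group $E_\theta$. We let $K$ be either $\SU(2)$ or a four-dimensional solvable group, a quotient of the oscillator group, and we write down left-invariant metrics $g_\varepsilon$ on $E_\theta\times K\times K$. The type of the spectrum turns out to depend on the arithmetic of $\theta$.

\begin{theorem}\label{precise}
Let $\theta>0$, and endow $G=E_\theta\times K\times K$ with the metric $g_\varepsilon$, where $\varepsilon\geq0$ is sufficiently small. Then $\sigma(G)=[2,+\infty)$, and there is a non-zero closed subspace of $L^2(G)$, reducing the Laplacian, on which the following holds.
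\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $\varepsilon=0$, the spectrum consists of one eigenvalue.
\item If $\varepsilon>0$ and $\theta$ is rational, the spectrum is purely absolutely continuous.
\item If $\varepsilon>0$ and $\theta$ is irrational, the spectrum is purely singular continuous, and it is a Cantor set of Lebesgue measure zero.
\end{enumerate}
\end{theorem}

It has long been known that Lie groups which are not of type I lead to quasi-periodic operators. This alone does not produce singular spectrum. Such operators usually appear in $L^2(G)$ in families, with a continuous coupling constant, and integration over the coupling constant tends to smooth the spectral measure. The group $E_\theta$ is obtained from Dixmier's group \cite{Di} by making the center compact and adjoining dilations. These two changes remove the continuous parameters (for square-integrable factor representations in general, see \cite{Ro}). The price is that the coupling constants become variables, which may drift to zero. We use the factors $K$ to confine them, by the same Morse potential that creates the Landau levels of the hyperbolic plane \cite{Co}. What is left is a perturbation of Harper's operator.

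This perturbation has infinite range in both variables, so we need a result about Harper's operator that survives such perturbations. Let $U_1,U_2$ be unitary operators with $U_1U_2=e^{2\pi i\theta}U_2U_1$. For a summable function $h$ on $\Z^2$, put
\begin{equation}\label{weyl}
W(h):=\sum_{n\in\Z^2}h(n)\,e^{-\pi i\theta n_1n_2}\,U_1^{n_1}U_2^{n_2}.
\end{equation}
If $h_0$ is the indicator function of the four unit vectors, then $W(h_0)=U_1+U_1^*+U_2+U_2^*$ is Harper's operator, also known as the critical almost Mathieu operator.

\begin{theorem}\label{harper}
Let $h\colon\Z^2\to\C$ satisfy $h(-n)=\overline{h(n)}$ and
\[
\sum_{n\in\Z^2}|h(n)-h_0(n)|\,100^{|n_1|+|n_2|}\leq\frac12 .
\]
Suppose that $h\circ J=h$ for one of the four maps $J(n_1,n_2)=(\pm n_2,\pm n_1)$. Then, for every irrational $\theta$, the spectrum of $W(h)$ is a Cantor set of Lebesgue measure zero and the density of states has no atoms.
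\end{theorem}

For $h=h_0$, the vanishing of the measure is due to Last \cite{La} for almost every $\theta$ and to Avila and Krikorian \cite{AK} in the remaining cases. Another proof was given by Jitomirskaya and Krasovsky \cite{JK}. These proofs rely on the operator being a Jacobi matrix, as does the treatment of the extended Harper model in \cite{AJM}. The renormalization of Helffer and Sj\"ostrand \cite{HS} allows symmetric perturbations, but it requires all partial quotients of $\theta$ to be large. The symmetry assumption cannot be dropped, since the non-critical almost Mathieu operator has spectrum of positive measure.

Our proof of Theorem \ref{harper} is elementary and does not use reducibility. It borrows the complexification of the phase from Herman \cite{He} and Avila \cite{Av}, the expansion of the determinant from Chambers \cite{Ch}, and the comparison of nearby frequencies from Avron, van Mouche and Simon \cite{AMS}. The step that we have not seen elsewhere is Proposition \ref{kink}. There the boundary behavior of a harmonic function, as in the work of Deift and Simon \cite{DS}, is played off against a deformation that breaks the symmetry.

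Our groups are neither unimodular nor contractible. We do not know whether singular continuous spectrum can occur on a unimodular Lie group or on a contractible homogeneous manifold, and we have not tried to minimize the dimension.

The paper is organized as follows. Section \ref{sec prelim} collects facts about Laplacians of Lie groups and about rotation algebras. Theorem \ref{harper} is proved in Section \ref{sec harper}. In Section \ref{sec band}, we show how perturbations of Harper's operator arise from a degenerate eigenvalue. In Section \ref{sec groups}, we construct the groups and prove Theorems \ref{main} and \ref{precise}.

\section{Preliminaries}\label{sec prelim}

Laplacians are non-negative, and $\sigma(M)$ and $\lambda_0(M)$ denote the spectrum of the Laplacian on $M$ and its bottom. We write $D_x=-i\partial_x$, and $|n|=|n_1|+|n_2|$ for $n\in\Z^2$.

\subsection{Lie groups}

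Let $G$ be a connected Lie group with a left-invariant metric, and let $Y_1,\dots,Y_m$ be an orthonormal basis of its Lie algebra. For a unitary representation $\pi$ of $G$, the operator $-\sum_i d\pi(Y_i)^2$ is essentially self-adjoint on the smooth vectors \cite{NS}. Its closure $\Delta_\pi$ is the operator associated with the closed form $\sum_i\|d\pi(Y_i)v\|^2$.

\begin{lemma}\label{summand}
If $\pi$ is contained in the right regular representation of $G$, then
\[
\Delta_\pi+\frac14\sum_{i=1}^m(\tr(\ad Y_i))^2
\]
is unitarily equivalent to the restriction of the Laplacian of $G$ to a reducing subspace.
\end{lemma}

\begin{proof}
The right regular representation is $(r(g)f)(x)=\det(\Ad g)^{-1/2}f(xg)$, so that $dr(Y)=Y-\frac12\tr(\ad Y)$. This operator is skew-symmetric. Hence
\[
\Delta=\sum_iY_i^*Y_i=-\sum_idr(Y_i)^2+\frac14\sum_i(\tr(\ad Y_i))^2
\]
on $C_c^\infty(G)$, which is a core for $\Delta$. Any closed $r$-invariant subspace reduces $\Delta_r$.
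\end{proof}

\subsection{Rotation algebras}

For $\theta\in\R$, let $\mathcal A_\theta$ be $\ell^1(\Z^2)$ with the product, involution and trace
\[
(ab)(n)=\sum_m e^{\pi i\theta(m_1n_2-m_2n_1)}a(m)b(n-m),\qquad a^*(n)=\overline{a(-n)},\qquad\tau(a)=a(0).
\]
The indicator function of $n$ is a unitary element $w^n$, and $w^0=1$. We fix $\rho:=100$ and $\kappa:=\log\rho$, and use the two submultiplicative norms
\[
\|a\|_1=\sum_n|a(n)|,\qquad\|a\|_\rho=\sum_n|a(n)|\rho^{|n|}.
\]

Formula \eqref{weyl} defines a $*$-representation of $\mathcal A_\theta$. Resolvents and continuous functions of self-adjoint elements are taken in the enveloping $C^*$-algebra, on which $\tau$ is a faithful tracial state. The \emph{density of states} of $h=h^*$ is the probability measure $\nu$ with $\int f\,d\nu=\tau(f(h))$. Its support $\Sigma$ is the spectrum of $h$. If the coefficients $h(n)$ are kept fixed, then the moments of $\nu$ are continuous in $\theta$, so $\nu$ is weakly continuous in $\theta$. For irrational $\theta$ the $C^*$-algebra is simple (cf.\ \cite{Ri}), and hence $\sigma(W(h))=\Sigma$ for every choice of $U_1,U_2$.

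We use three representations. The first one acts on $\ell^2(\Z)$ and depends on a phase $\omega\in\R$. It is given by $U_1\psi(x)=\psi(x-1)$ and $U_2\psi(x)=e^{i(\omega-2\pi\theta x)}\psi(x)$. Here $W(a)$ is the matrix
\begin{equation}\label{matrix}
a_{\theta,\omega}(x,y)=\sum_{l\in\Z}a(x-y,l)\,e^{il(\omega-\pi\theta(x+y))}.
\end{equation}
In particular, $\tau(a)$ is the mean of $a_{\theta,\omega}(0,0)$ over $\omega\in[0,2\pi]$.

The second one exists if $\theta=p/q$ with $p,q$ coprime. Let $M$ be an operator on $\ell^2(\Z)$ with summable rows that commutes with the shift by $q$. Its \emph{Bloch matrices} $M[k_1]$, $k_1\in\R$, are the $q\times q$ matrices by which the kernel $e^{ik_1(x-y)}M(x,y)$ acts on $q$-periodic sequences, and $M$ is their direct integral. We denote the Bloch matrices of $a_{p/q,k_2}$ by $a[k]$, where $k=(k_1,k_2)$. Thus $a[k]=\sum_na(n)e^{ik\cdot n}w^n[0]$. The matrix $w^n[0]$ has trace zero unless $n\in q\Z^2$. Therefore $\tau(a)$ is the mean of $q^{-1}\Tr a[k]$ over $k$, and
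\begin{equation}\label{trace}
|q^{-1}\Tr a[k]-\tau(a)|\leq\sum_{|n|\geq q}|a(n)|.
\end{equation}
It follows that $\nu$ is the mean of the normalized eigenvalue counting measures of the $h[k]$, and that $\Sigma$ is a union of at most $q$ intervals. Conjugation by powers of $w^{e_1}[0]$ and $w^{e_2}[0]$ shows that $\det a[k]$ has period $2\pi/q$ in both variables.

The third representation is the one that occurs on the Lie group.

\begin{lemma}\label{line}
Let $\theta>0$, and let $U_1g(\omega)=g(\omega+2\pi\theta)$ and $U_2g(\omega)=e^{i\omega}g(\omega)$ on $L^2(\R)$. Then $W$ is injective, and for $h=h^*$ every spectral measure of $W(h)$ is absolutely continuous with respect to $\nu$.
\end{lemma}

\begin{proof}
If $g$ is bounded and supported in an interval of length less than $2\pi\theta$, then
\[
\langle W(a)g,g\rangle=\int_\R|g(\omega)|^2a_{\theta,\omega}(0,0)\,d\omega .
\]
Applying this to polynomials in $h$, we see that the spectral measure of $g$ is at most a constant multiple of $\nu$. Such functions $g$ span a dense subspace, which proves the second claim. If $W(a)=0$, then the same identity gives $\sum_n|a(n)|^2=\tau(a^*a)=0$.
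\end{proof}

\section{Perturbations of Harper's operator}\label{sec harper}

In this section we prove Theorem \ref{harper}. Let $\mathcal N$ be the set of self-adjoint $h$ with $\|h-h_0\|_\rho\leq1$. For $h\in\mathcal N$ we have $\Sigma\subset[-5,5]$. We put $I:=[-6,6]$ and
\[
u(z):=\int\log|t-z|\,d\nu(t).
\]

The plan is as follows. Each of the two coordinate directions yields a lower bound for $u$ on $I$, and the symmetry makes the two bounds equal. In Subsection \ref{subsec kink}, we show that the common bound is attained only on a null set. In Subsection \ref{subsec above}, we show that almost no energy at which it is not attained belongs to $\Sigma$.

\subsection{Two lower bounds}

For $h\in\mathcal N$, $\lambda\in I$ and $j=1,2$, define $m_j,b_j\in\mathcal A_\theta$ by
\[
m_j(n)=\rho^{n_j}(h-\lambda)(n),\qquad m_j=\rho\,w^{e_j}(1+b_j).
\]
Then $\|b_j\|_1\leq(\rho^{-1}+2+1+6)/\rho<1/10$. So we may use the power series of the logarithm to define
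\[
c_j(\lambda):=\re\tau(\log(1+b_j)).
\]
This quantity is real analytic in $(h,\lambda)$, it is continuous in $\theta$, and $|c_j|<1/9$.

For $\theta=p/q$, let $D(k):=\det(h-\lambda)[k]$. This function is holomorphic for $|\im k_1|,|\im k_2|<\kappa$ and continuous up to the boundary. Since $(h-\lambda)[k-i\kappa e_j]=m_j[k]$, we have
\begin{equation}\label{boundary det}
D(k-i\kappa e_j)=\pm\rho^qe^{iqk_j}\exp\big(\Tr\,(\log(1+b_j))[k]\big)\qquad\text{for }k\in\R^2 .
\end{equation}

\begin{lemma}\label{lower}
For any $\theta\in\R$, $h\in\mathcal N$ and $\lambda\in I$, the following holds.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\frac12\tau(\log(m_j^*m_j))=\kappa+c_j(\lambda)$.
\item $u(\lambda)\geq c_j(\lambda)$. In particular, $\nu$ has no atoms.
\item If $h\circ J=h$, with $J$ as in Theorem \ref{harper}, then $c_1=c_2$.
\item If $\theta$ is rational, then $\nu$ is absolutely continuous.
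\end{enumerate}
\end{lemma}

\begin{proof}
Let first $\theta=p/q$. By \eqref{boundary det}, the mean of $\log|D(k-i\kappa e_j)|$ over $k\in\R^2$ is $q(\kappa+c_j)$, which is (i). Fix the other coordinate of $k$ and regard $D$ as a function of $\zeta=e^{ik_j}$. The mean of $\log|D|$ over the circle $|\zeta|=r$ is a convex function of $\log r$. Its slope at $r=\rho$ is the winding number of $D$, which equals $q$ by \eqref{boundary det}. Hence its value at $r=1$ is at least its value at $r=\rho$ minus $q\kappa$. Averaging over the other coordinate gives (ii). Moreover, for fixed $k_2$ the eigenvalues of $h[k]$ can be arranged in real analytic branches in $k_1$. No branch is constant, since by \eqref{boundary det} the function $D(\cdot,k_2)$ does not vanish identically for any $\lambda\in I$. This proves (iv).

Both sides of (i) are continuous in $\theta$, and $u(\lambda)$ is upper semi-continuous in $\theta$. So (i) and (ii) extend to all $\theta$.

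The map $a\mapsto a\circ J$ is an automorphism or an anti-automorphism of $\mathcal A_\theta$, according to the sign of $\det J$. It preserves the involution and the trace, and it takes $m_1$ to $m_2$ or to $m_2^*$. Thus (iii) follows from (i).
\end{proof}

\subsection{Energies at which the bound is attained}\label{subsec kink}

When the symmetry is broken, $\max(c_1,c_2)$ has a corner as a function of the deformation parameter. On the other hand, $u$ is smooth in this parameter off the real axis. These two facts are compatible only where the density of states is infinite.

\begin{proposition}\label{kink}
Let $h=h^*$ satisfy $\|h-h_0\|_\rho\leq1/2$ and $c_1=c_2=:c$. Then the set of $\lambda\in[-5,5]$ with $u(\lambda)=c(\lambda)$ has Lebesgue measure zero.
\end{proposition}

\begin{proof}
Put $v:=w^{e_1}+w^{-e_1}$. For small real $t$ we have $h+tv\in\mathcal N$, and we denote the corresponding functions by $u_t$ and $c_{j,t}$. The $t$-derivatives of $b_1$ and $b_2$ are $1+\rho^{-2}w^{-2e_1}$ and $\rho^{-1}w^{-e_2}v$. Since $\partial_tc_{j,t}=\re\tau((1+b_j)^{-1}\partial_tb_j)$ and $\|b_j\|_1<1/10$, we obtain
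\begin{equation}\label{split}
\partial_tc_{1,t}-\partial_tc_{2,t}\geq1/2 .
\end{equation}
Let $f_t:=c_{1,t}+c_{2,-t}$ on $I$ and $f_t:=0$ outside $I$. Then
\begin{equation}\label{pointwise}
u_t+u_{-t}\geq f_t\quad\text{on }\R .
\end{equation}
On $I$ this is Lemma \ref{lower}(ii). Outside $I$ it holds because the distance to the spectrum is at least one.

Fix $\lambda\in[-5,5]$ and let $y>0$. Twice the Poisson kernel at $\lambda+iy$ minus the Poisson kernel at $\lambda+2iy$ is
\[
P_y(s)=\frac{6y^3}{\pi((s-\lambda)^2+y^2)((s-\lambda)^2+4y^2)} .
\]
This is a probability density, symmetric about $\lambda$, with variance $O(y^2)$. Since $f_t$ is bounded and smooth near $\lambda$, uniformly in $t$, inequality \eqref{split} gives for small $t>0$
\begin{equation}\label{right}
\int P_yf_t=f_t(\lambda)+O(y^2)\geq2c(\lambda)+t/2-O(t^2+y^2).
\end{equation}
The Poisson integral of the restriction of $u_t$ to $\R$ is $u_t$. Hence
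\begin{equation}\label{poisson}
\int P_yu_t=2u_t(\lambda+iy)-u_t(\lambda+2iy).
\end{equation}

Set $\phi(y):=u(\lambda+iy)$, so that $\phi'(y)=\int y\,|s-\lambda-iy|^{-2}\,d\nu(s)$. By Fatou's theorem, $\phi'(y)$ has a finite limit $L$ as $y\to0$, for almost every $\lambda$. It therefore suffices to show that $u(\lambda)\neq c(\lambda)$ whenever this limit exists and is finite. Suppose that $u(\lambda)=c(\lambda)$. Then $\phi(y)=c(\lambda)+Ly+o(y)$, and so
\begin{equation}\label{cancel}
2\phi(y)-\phi(2y)=c(\lambda)+o(y).
\end{equation}

Let $z=\lambda+iy$ and $R_t:=(h+tv-z)^{-1}$. Then $\partial_t^2u_t(z)=-\re\tau(R_tvR_tv)$. For $|t|\leq y/4$ we have $R_t=(1+tR_0v)^{-1}R_0$, and $tR_0v$ has operator norm at most $1/2$. Thus
\[
|\partial_t^2u_t(z)|\leq4\tau(R_t^*R_t)\leq16\,\tau(R_0^*R_0)=16\,\phi'(y)/y .
\]
The same estimate holds with $2y$ in place of $y$. Take $t=\delta y$ with $0<\delta<1/4$. From \eqref{poisson} and \eqref{cancel} we get, with an absolute constant $C$,
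\[
\int P_y(u_t+u_{-t})\leq2c(\lambda)+CL\delta^2y+o(y).
\]
Compare this with \eqref{right} by means of \eqref{pointwise}, divide by $y$ and let $y\to0$. The result is $\delta/2\leq CL\delta^2$, which is false for small $\delta$.
\end{proof}

\subsection{Energies above the bound}\label{subsec above}

Throughout this subsection, $\theta$ is irrational, $h\in\mathcal N$ and $c_1=c_2=:c$. Let $p/q$ run through a sequence of reduced fractions with $q\to\infty$ and $|\theta-p/q|\leq q^{-2}$. Keeping the coefficients of $h$ fixed, we write $u_q$ and $\Sigma_q$ for the objects at flux $p/q$.

The map $t\mapsto\log|t-\cdot|$ is continuous with values in $L^1(I)$, and the densities of states converge weakly. Hence $u_q\to u$ in $L^1(I)$. After passing to a subsequence, we may assume that $u_q\to u$ almost everywhere. In the next three lemmas we fix $\lambda\in I$ such that
\begin{equation}\label{good energy}
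u_q(\lambda)\to u(\lambda)\quad\text{and}\quad\gamma:=u(\lambda)-c(\lambda)>0,
\end{equation}
and we put $\delta:=\min(\gamma/2,1)$. We omit $\lambda$ from $u$ and $c$. The symbol $o(1)$ refers to $q\to\infty$.

\begin{lemma}\label{determinant}
Uniformly for $k\in\R^2$ and $|\epsilon|\leq\delta$, we have $|D(k-i\epsilon e_1)|\geq e^{q(u-o(1))}$. In particular, $\lambda\notin\Sigma_q$ for large $q$.
\end{lemma}

\begin{proof}
Expand $D(k)=\sum_{n\in\Z^2}D_ne^{iqn\cdot k}$. Since $D$ is real on $\R^2$, we have $D_{-n}=\overline{D_n}$. The matrix $(h-\lambda)[k]$ has norm at most $3\rho$ whenever $|\im k_1|,|\im k_2|\leq\kappa$. Shifting the contour, we find that
\[
|D_n|\leq(3\rho^{1-|n|})^q .
\]

For $|n|=1$ we use \eqref{boundary det} instead. The coefficients of $\log(1+b_j)$ are dominated by a summable sequence that does not depend on the flux. So \eqref{trace} and the continuity of $c_j$ in $\theta$ yield $|D_{\pm e_j}|\leq e^{q(c+o(1))}$. Since $3e^2/\rho<e^{-1}$ and $c>-1/9$, summation gives
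\[
|D(k-i\epsilon e_1)-D_0|\leq e^{q(c+\gamma/2+o(1))}\qquad\text{for }|\epsilon|\leq\delta .
\]

The mean of $\log|D|$ over $\R^2$ is $qu_q=q(c+\gamma+o(1))$. Hence $|D_0|\geq e^{q(u-o(1))}$, and the term $D_0$ dominates all the others.
\end{proof}

The next lemma shows that the resolvent of the periodic operator is localized on a scale much shorter than the period. The weight in its proof is concentrated on a small part of each period.

\begin{lemma}\label{green}
Let $0<s<\delta/\kappa$ and $\ell:=\lfloor sq\rfloor$. Uniformly in $\omega$, the matrix $R:=(h_{p/q,\omega}-\lambda)^{-1}$ satisfies
\[
|R(x,y)|\leq\exp\Big(-\gamma\ell+o(q)-\kappa\ell\Big\lfloor\frac{|x-y|-\ell}{q}\Big\rfloor\Big)\qquad\text{for }|x-y|\geq\ell .
\]
\end{lemma}

\begin{proof}
Since $R$ is self-adjoint, we may assume that $x>y$. Define $\varphi\colon\Z\to\R$ by $\varphi(y)=0$ and
\[
\varphi(x+1)-\varphi(x)=\begin{cases}\kappa&\text{if }x-y\equiv0,1,\dots,\ell-1\pmod q,\\0&\text{otherwise.}\end{cases}
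\]
For $|\re\zeta|\leq1$, the operator $M_\zeta:=e^{\zeta\varphi}(h_{p/q,\omega}-\lambda)e^{-\zeta\varphi}$ is bounded and commutes with the shift by $q$. The function $\varphi(x)-\kappa\ell x/q$ is $q$-periodic. So the Bloch matrix $M_\zeta[k_1]$ is similar to $(h-\lambda)[k-i\zeta\kappa\ell q^{-1}e_1]$, where $k_2=\omega$.

By Lemma \ref{determinant}, $M_\zeta$ is therefore invertible. The entries of its inverse are $e^{\zeta(\varphi(x)-\varphi(x'))}R(x,x')$. This is clear for imaginary $\zeta$ and follows in general by analytic continuation. With $M:=M_1$ we thus have
\begin{equation}\label{entry}
|R(x,y)|\leq e^{-\varphi(x)}\sup_{k_1}\|M[k_1]^{-1}\|\qquad\text{and}\qquad|\det M[k_1]|\geq e^{q(u-o(1))}.
\end{equation}

We claim that for every continuous function $f$, uniformly in $k_1$, $\omega$ and $y$,
\begin{equation}\label{szego}
q^{-1}\Tr f(M[k_1]^*M[k_1])\to s\,\tau(f(m_1^*m_1))+(1-s)\,\tau(f((h-\lambda)^2)),
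\end{equation}
where the right hand side is computed at flux $\theta$. Because $\varphi$ is $\kappa$-Lipschitz, a change in $h$ changes $M$ by at most its $\|\cdot\|_\rho$-norm. By approximation, we may thus assume that $h$ has finite support and that $f$ is a polynomial.

Then, apart from a bounded number of sites per period, the diagonal entries of $f(M^*M)$ are those of $f(m_1^*m_1)$ on the $\ell$ sites where $\varphi$ increases, and those of $f((h-\lambda)^2)$ on the other $q-\ell$ sites. By \eqref{matrix}, the diagonal entry at $x$ of a finitely supported $a$ is $\sum_la(0,l)e^{il(\omega-2\pi xp/q)}$. Its mean over a long interval tends to $a(0)$, because $lp/q\to l\theta\notin\Z$ for $l\neq0$. This proves \eqref{szego}.

The number $\|M[k_1]^{-1}\|\,|\det M[k_1]|$ is the product of all singular values of $M[k_1]$ but the smallest. For every $\eta>0$ it is at most $\eta^{-1}\det(M[k_1]^*M[k_1]+\eta^2)^{1/2}$. We apply \eqref{szego} to $f(t)=\frac12\log(t+\eta^2)$ and then let $\eta\to0$. By Lemma \ref{lower}(i) and \eqref{entry},
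\[
\limsup_{q\to\infty}\ q^{-1}\sup_{k_1,\omega,y}\log\|M[k_1]^{-1}\|\leq s(\kappa+c)+(1-s)u-u=s(\kappa-\gamma).
\]
Finally, $\varphi(x)\geq\kappa\ell\,(1+\lfloor(x-y-\ell)/q\rfloor)$ for $x\geq y+\ell$, and the assertion follows from \eqref{entry}.
\end{proof}

\begin{lemma}\label{distance}
If $\lambda\in\Sigma$, then $q\dist(\lambda,\Sigma_q)\to0$.
\end{lemma}

\begin{proof}
Suppose that $\dist(\lambda,\Sigma_q)\geq r/q$ along a subsequence, for some $r>0$. Let $s$ and $\ell$ be as in Lemma \ref{green}. In this proof, $C$ denotes absolute constants.

Divide $\Z$ into consecutive blocks $B$ of length $\ell$. Let $x_B$ be the first point of $B$, and let $B'$ be the union of $B$ and its two neighbors. Put
\[
H:=h_{\theta,0},\qquad H_B:=h_{p/q,\omega_B}\ \text{ with }\ \omega_B:=-2\pi(\theta-p/q)x_B,\qquad R_B:=(H_B-\lambda)^{-1}.
\]
Then $\|R_B\|\leq q/r$, and \eqref{matrix} shows that
\[
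|(H_B-H)(x,y)|\leq Cq^{-2}(1+|x-x_B|)\,e^{-|x-y|}.
\]
Given $\psi\in\ell^2(\Z)$, let $\xi:=(H-\lambda)\psi$ and $\tilde\psi:=e^{-|\cdot|}*|\psi|$, so that $\|\tilde\psi\|\leq C\|\psi\|$. We have $\psi=R_B\xi_B$, where $\xi_B:=\xi+(H_B-H)\psi$ satisfies
\[
|\xi_B(x)|\leq|\xi(x)|+Cq^{-2}(1+|x-x_B|)\,\tilde\psi(x).
\]

We estimate $\psi$ on $B$ by splitting $\xi_B$ into its parts inside and outside $B'$. The first part contributes
\[
\|R_B(1_{B'}\xi_B)\|\leq(q/r)\big(\|1_{B'}\xi\|+C\ell q^{-2}\|1_{B'}\tilde\psi\|\big).
\]
By Lemma \ref{green}, the contribution of the second part is bounded on $B$, pointwise, by the convolution of $|\xi|+\tilde\psi$ with a sequence that does not depend on $B$ and whose $\ell^1$-norm tends to zero. Summing the squares over all blocks gives
\[
\|\psi\|\leq C(1+q/r)\|(H-\lambda)\psi\|+(Cs/r+o(1))\|\psi\| .
\]
Choose $s$ with $Cs/r<1/2$, and then $q$ large. It follows that the self-adjoint operator $H-\lambda$ is invertible, which contradicts $\lambda\in\Sigma=\sigma(H)$.
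\end{proof}

\noindent\emph{Proof of Theorem \ref{harper}:} By Lemma \ref{lower}, we have $c_1=c_2=c$ and $u\geq c$ on $I$, and $\nu$ has no atoms. By Proposition \ref{kink}, the set $\Sigma\cap\{u=c\}$ is null.

Let $\Lambda$ be the set of $\lambda\in\Sigma$ that satisfy \eqref{good energy}. It differs from $\Sigma\cap\{u>c\}$ by a null set. Fix $r>0$. By Lemmas \ref{determinant} and \ref{distance}, every point of $\Lambda$ belongs to
\[
\{\lambda:0<\dist(\lambda,\Sigma_q)\leq r/q\}
\]
for all large $q$. This set has measure at most $2r$, because $\Sigma_q$ is a union of at most $q$ intervals. By Fatou's lemma, $\Lambda$ has measure at most $2r$. Since $r$ is arbitrary, $\Sigma$ is a null set. It has no isolated points, being the support of a measure without atoms, and so it is a Cantor set. \qed

\section{Splitting of a degenerate eigenvalue}\label{sec band}

In this section, $\theta>0$, and $U_1,U_2$ and $W$ act on $L^2(\R)$ as in Lemma \ref{line}. Let $H$ be a self-adjoint operator on a Hilbert space $\mathcal K$. Assume that the bottom $\mu_0$ of its spectrum is an isolated, simple eigenvalue, with unit eigenvector $\Omega$. Let $F_1,F_2$ be closed operators such that $F_j$ and $F_j^*$ are defined on the domain of $H$. For small $\varepsilon$, the operator
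\begin{equation}\label{Heps}
H_\varepsilon:=1\otimes H+\varepsilon V,\qquad V:=\sum_{j=1}^2\big(U_j\otimes F_j+U_j^*\otimes F_j^*\big),
\end{equation}
is self-adjoint on the domain of $1\otimes H$. The eigenvalue $\mu_0$ of $H_0$ has infinite multiplicity. The next proposition, a form of degenerate perturbation theory (cf.\ \cite{Ka}), describes what becomes of it.

\begin{proposition}\label{band}
Suppose that $\mu:=\langle F_1\Omega,\Omega\rangle>0$, and that there is an anti-unitary operator on $\mathcal K$ which commutes with $H$ and interchanges $F_1$ and $F_2$ by conjugation. Then, for all small $\varepsilon>0$, the restriction of $H_\varepsilon$ to some spectral subspace is unitarily equivalent to $\mu_0+\varepsilon\mu W(h)$, where $h$ satisfies the assumptions of Theorem \ref{harper}.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a circle about $\mu_0$ that separates it from the rest of $\sigma(H)$, and let $P_\varepsilon$ be the spectral projection of $H_\varepsilon$ for the interior of $\Gamma$. Define the isometry $\iota g:=g\otimes\Omega$, so that $P_0=\iota\iota^*$. Write $U_{-j}=U_j^*$, $F_{-j}=F_j^*$, $e_{-j}=-e_j$ and $R=(z-H)^{-1}$.

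For $z\in\Gamma$ and small $\varepsilon$, the Neumann series shows that $\iota^*(z-H_\varepsilon)^{-1}\iota=W(a_z)$, where
\[
a_z:=\sum_{m\geq0}\varepsilon^m\sum_{i_1,\dots,i_m\in\{\pm1,\pm2\}}\langle RF_{i_1}R\cdots F_{i_m}R\,\Omega,\Omega\rangle\;w^{e_{i_1}}\cdots w^{e_{i_m}} .
\]
The operators $F_iR$ are uniformly bounded on $\Gamma$, so this series converges in the norm $\|\cdot\|_\rho$. The anti-unitary operator maps $\Omega$ to a multiple of itself, whence $\langle F_i\Omega,\Omega\rangle=\mu$ for all $i$. Thus, in this norm,
\[
a_z=(z-\mu_0)^{-1}+\varepsilon\mu(z-\mu_0)^{-2}h_0+O(\varepsilon^2).
\]
Consequently,
\[
A:=\frac1{2\pi i}\oint_\Gamma a_z\,dz=1+O(\varepsilon^2),\qquad B:=\frac1{2\pi i}\oint_\Gamma(z-\mu_0)a_z\,dz=\varepsilon\mu h_0+O(\varepsilon^2).
\]
We have $W(A)=\iota^*P_\varepsilon\iota$ and $W(B)=\iota^*(H_\varepsilon-\mu_0)P_\varepsilon\iota$. Since $W$ is injective, $A$ and $B$ are self-adjoint. Using the binomial series, set
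\[
h:=(\varepsilon\mu)^{-1}A^{-1/2}BA^{-1/2}.
\]
Then $h=h^*$ and $\|h-h_0\|_\rho=O(\varepsilon)$. As $\|P_\varepsilon-P_0\|<1$, the operator $P_\varepsilon\iota W(A^{-1/2})$ is unitary from $L^2(\R)$ onto the range of $P_\varepsilon$. It transforms $H_\varepsilon$ into $\mu_0+\varepsilon\mu W(h)$.

It remains to check the symmetry. The formula $(\vartheta a)(n_1,n_2)=\overline{a(n_2,n_1)}$ defines an antilinear automorphism of $\mathcal A_\theta$ that interchanges $w^{\pm e_1}$ and $w^{\pm e_2}$. The anti-unitary operator shows that $\vartheta a_z=a_{\bar z}$. Hence $\vartheta$ fixes $A$, $B$ and $h$. Together with $h=h^*$, this gives $h(n_1,n_2)=h(-n_2,-n_1)$.
\end{proof}

\section{The spectrum of the Lie groups}\label{sec groups}

\subsection{The groups and their metrics}

Fix $\theta>0$ and put $\beta:=1/(2\pi\theta)$. Consider the solvable Lie algebra with basis $Z$ and $S_j,X_j,A_j,B_j$, $j=1,2$, whose non-zero brackets are
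\[
[X_1,X_2]=-\beta Z,\quad[S_j,A_j]=A_j,\quad[S_j,B_j]=B_j,\quad[X_j,A_j]=-B_j,\quad[X_j,B_j]=A_j .
\]
Let $E_\theta$ be the quotient of the corresponding simply connected group by the central subgroup $\exp(2\pi\Z Z)$. It is a semidirect product $\C^2\rtimes(N\times\R^2)$, where $N$ is a Heisenberg group with compact center. It is diffeomorphic to $\R^8\times S^1$.

Let $\chi$ be the character of the abelian normal subgroup $\C^2\times\exp(\R Z)$ with $d\chi(A_j)=d\chi(Z)=i$ and $d\chi(B_j)=0$. The representation $\pi_E$ induced from $\chi$ acts on $L^2(\R^4)$, with coordinates $x_1,x_2,s_1,s_2$, by
\[
S_j\mapsto\partial_{s_j},\qquad X_j\mapsto i\Pi_j,\qquad A_j\mapsto ie^{s_j}\cos x_j,\qquad B_j\mapsto ie^{s_j}\sin x_j,\qquad Z\mapsto i,
\]
where $\Pi_1:=D_{x_1}$ and $\Pi_2:=D_{x_2}-\beta x_1$.

By induction in stages, the regular representation of $E_\theta$ is the direct integral of the representations induced from all characters of $\C^2\times\exp(\R Z)$. The orbit of $\chi$ is $(\C\smallsetminus\{0\})^2\times\{1\}$, which is open in the dual group $\C^2\times\Z$, and conjugate characters induce equivalent representations. Therefore \emph{$\pi_E$ is contained in the regular representation}.

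We define the two choices of $K$ simultaneously. Let $\mathcal F$ be a Hilbert space with orthonormal basis $(f_l)$, where $l\in\{0,1\}$ in the first case and $l\in\{0,1,2,\dots\}$ in the second. Put
\[
\sn f_l=lf_l,\qquad\sa f_l=\sqrt l\,f_{l-1},\qquad\spp=\sa+\sa^*,\qquad\sq=i(\sa^*-\sa).
\]
Let $n_0:=1/2$ in the first case and $n_0:=9/2$ in the second.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item In the first case, $i\spp$, $i\sq$ and $i(\sn-n_0)$ generate the group $K=\SU(2)$.
\item In the second case, $i\spp$, $i\sq$, $i\sn$ and $i$ generate a four-dimensional solvable group $K$ of unitary operators. It is the semidirect product of a Heisenberg group with compact center and a circle.
\end{enumerate}
In both cases the representation $\pi_K$ on $\mathcal F$ is irreducible and square-integrable (in (b), the matrix coefficient of $f_0$ is a Gaussian). So it is contained in the regular representation. We denote by $P,Q,R$ the elements of the Lie algebra of $K$ that act by $i\spp,i\sq,i(\sn-n_0)$. In case (b), we denote by $Z'$ the element that acts by $i$.

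Let $G:=E_\theta\times K\times K$, and use the index $j$ for the $j$-th factor $K$. The group $G$ is amenable of dimension $15$ in case (a), and solvable of dimension $17$ in case (b). We define $g_\varepsilon$ to be the left-invariant metric for which the vectors
\begin{equation}\label{basis}
Z,\quad S_j,\quad X_j-R_j,\quad A_j-P_j,\quad B_j-Q_j,\quad P_j+\varepsilon Z,\quad Q_j,\quad R_j\qquad(j=1,2),
\end{equation}
together with $Z_1',Z_2'$ in case (b), form an orthonormal basis.

\subsection{The Laplacian in a square-integrable representation}

The following operator confines the variables $s_j$.

\begin{lemma}\label{morse}
Let $\sM:=D_s^2+e^{2s}-2e^s\spp+\sn(\sn-1)$ on $L^2(\R)\otimes\mathcal F$. The bottom of the spectrum of $\sM$ is an isolated, simple eigenvalue. Its normalized eigenvector $\phi$ satisfies $\langle\sa\phi,\phi\rangle>0$.
\end{lemma}

\begin{proof}
Put $\sM_0:=D_s^2+e^{2s}+\sn(\sn-1)\geq0$. The form of $e^s\spp$ is dominated by a multiple of the form of $e^s(\sn+1)^{1/2}$, and
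\[
\frac{e^s(l+1)^{1/2}}{1+e^{2s}+l^2}\to0\qquad\text{as }|s|+l\to\infty .
\]
By Rellich's theorem, $e^s\spp$ is form-compact relative to $\sM_0$. So $\sM$ is defined as a form sum, and its essential spectrum is contained in $[0,+\infty)$.

The function $g(s)=\exp(s/2-e^s)$ solves $(D_s^2+e^{2s}-2e^s)g=-g/4$. Hence $g\otimes(f_0+f_1)$ has Rayleigh quotient $-1/4$, and the bottom of the spectrum is an isolated eigenvalue $\lambda<0$.

Replacing the components $\phi_l$ of a vector by their absolute values does not increase the form of $\sM$. The components of a non-negative ground state satisfy
\[
(D_s^2+e^{2s}+l(l-1)-\lambda)\phi_l=2e^s(\sqrt l\,\phi_{l-1}+\sqrt{l+1}\,\phi_{l+1}),
\]
where absent components are zero. The operator on the left has a positive Green function, so all components are strictly positive. It follows that every real ground state has components of one strict sign. Two such vectors cannot be orthogonal, so the eigenvalue is simple. Positivity of the components also gives $\langle\sa\phi,\phi\rangle>0$.
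\end{proof}

\begin{proposition}\label{model}
Let $\pi:=\pi_E\otimes\pi_K\otimes\pi_K$, and let $\Delta_\pi$ be formed with the basis \eqref{basis}. For small $\varepsilon$ and up to an additive constant, $\Delta_\pi$ is unitarily equivalent to an operator $H_\varepsilon$ of the form \eqref{Heps}, where $H,F_1,F_2$ do not depend on $\varepsilon$ and satisfy the assumptions of Proposition \ref{band}.
\end{proposition}

\begin{proof}
All operators below are understood as quadratic forms on the space of $\psi$ for which $\partial_{s_j}\psi$, $\Pi_j\psi$, $e^{s_j}\psi$ and $\sn_j\psi$ are square-integrable. Up to a constant,
\begin{align*}
\Delta_\pi=\sum_{j=1}^2\Big(&D_{s_j}^2+(\Pi_j-\sn_j+n_0)^2+(e^{s_j}\cos x_j-\spp_j)^2+(e^{s_j}\sin x_j-\sq_j)^2\\
&+(\spp_j+\varepsilon)^2+\sq_j^2+(\sn_j-n_0)^2\Big).
\end{align*}
We have $\spp\cos x+\sq\sin x=e^{-ix}\sa+e^{ix}\sa^*$. Moreover, $2(\spp^2+\sq^2)+(\sn-n_0)^2$ differs from $\sn(\sn-1)$ by a constant. Indeed, both operators are scalar in case (a), while $\spp^2+\sq^2=4\sn+2$ in case (b).

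The unitary operator $T:=\exp\big(i\sum_jx_j(\sn_j-n_0)\big)$ preserves the form domain, and it satisfies $T^*\Pi_jT=\Pi_j+\sn_j-n_0$ and $T^*\sa_jT=e^{ix_j}\sa_j$. Hence, up to a constant,
\begin{equation}\label{rotated}
T^*\Delta_\pi T=\Pi_1^2+\Pi_2^2+\sM_1+\sM_2+2\varepsilon\sum_{j=1}^2\big(e^{ix_j}\sa_j+e^{-ix_j}\sa_j^*\big),
\end{equation}
where $\sM_j$ is the operator of Lemma \ref{morse} in the $j$-th variables.

Next, put $y_1:=x_1+\Pi_2/\beta$ and $y_2:=x_2-\Pi_1/\beta$. These operators commute with $\Pi_1$ and $\Pi_2$, and
\[
[\Pi_1,\Pi_2]=i\beta,\qquad[y_1,y_2]=-i/\beta=-2\pi i\theta .
\]
By the Stone--von Neumann theorem, $L^2(\R^2)=L^2(\R)\otimes\mathcal L$, where $e^{iy_j}$ acts on the first factor as the operator $U_j$ of Lemma \ref{line}, and $\Pi_1,\Pi_2$ act irreducibly on $\mathcal L$. Thus \eqref{rotated} has the form \eqref{Heps}, with $\mathcal K=\mathcal L\otimes(L^2(\R)\otimes\mathcal F)^{\otimes2}$ and
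\[
H=\Pi_1^2+\Pi_2^2+\sM_1+\sM_2,\qquad F_1=2e^{-i\Pi_2/\beta}\sa_1,\qquad F_2=2e^{i\Pi_1/\beta}\sa_2 .
\]
The operators $F_j$ and $F_j^*$ are defined on the form domain of $H$.

On $\mathcal L$, the operator $\Pi_1^2+\Pi_2^2$ is a harmonic oscillator with a Gaussian ground state $\Omega_0$. By Lemma \ref{morse}, the bottom of $\sigma(H)$ is an isolated, simple eigenvalue with eigenvector $\Omega=\Omega_0\otimes\phi\otimes\phi$, and
\[
\langle F_1\Omega,\Omega\rangle=2e^{-1/(4\beta)}\langle\sa\phi,\phi\rangle>0 .
\]

Finally, realize $\mathcal L$ as $L^2(\R)$ in such a way that $\Pi_1+\Pi_2$ is multiplication by the variable and $\Pi_1-\Pi_2$ is a real multiple of $D$. Complex conjugation then interchanges $\Pi_1$ and $\Pi_2$, and therefore also $e^{-i\Pi_2/\beta}$ and $e^{i\Pi_1/\beta}$. The operators $\sM$ and $\sa$ are real in the basis $(f_l)$. So complex conjugation on $\mathcal K$, followed by the exchange of the last two factors, commutes with $H$ and interchanges $F_1$ and $F_2$.
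\end{proof}

\subsection{Proofs of the main results}

\noindent\emph{Proof of Theorem \ref{precise}:} The representation $\pi$ is contained in the regular representation of $G$. By Lemma \ref{summand} and Proposition \ref{model}, the Laplacian of $(G,g_\varepsilon)$ has a direct summand that is unitarily equivalent to $H_\varepsilon$ plus a constant. For $\varepsilon=0$ this operator has an eigenvalue, which proves (i).

For small $\varepsilon>0$, Proposition \ref{band} provides a direct summand that is unitarily equivalent to $\varepsilon\mu W(h)$ plus a constant, where $h$ satisfies the assumptions of Theorem \ref{harper}. By Lemma \ref{line}, the spectral measures of $W(h)$ are absolutely continuous with respect to $\nu$. If $\theta$ is rational, then $\nu$ is absolutely continuous by Lemma \ref{lower}(iv), and (ii) follows. If $\theta$ is irrational, then Theorem \ref{harper} says that $\nu$ has no atoms and that $\sigma(W(h))$ is a Cantor set of measure zero. This is (iii).

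It remains to locate the spectrum. We have $\tr(\ad S_j)=2$, and $\tr\ad$ vanishes on the other vectors of the orthonormal basis. So $\lambda_0(G)=2$, by \eqref{bottom}. The natural homomorphism $G\to\R^2$, onto the subgroup generated by $S_1$ and $S_2$, has a connected, amenable and unimodular kernel. It is a Riemannian submersion onto a flat plane, arising from the action of this kernel.

For such a submersion over a complete base, \cite[Theorem 1.3]{Po} states that $\lambda_0(G)=\lambda_0(S)$ and $\sigma(S)\subset\sigma(G)$. Here $S=\Delta+\frac14\|\xi\|^2-\frac12\operatorname{div}\xi$ is an operator on the base, and $\xi$ is the projected mean curvature of the fibers. In our case $\xi$ is translation invariant, so $S$ is the Laplacian of $\R^2$ plus a constant, and $\sigma(S)$ is a half-line. We conclude that $\sigma(G)=[2,+\infty)$. \qed

\medskip

\noindent\emph{Proof of Theorem \ref{main}:} The first assertion is Theorem \ref{precise}(iii) in case (b).

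For the second, let $G$ be the group of case (a), with $\theta$ irrational and $\varepsilon>0$ small, and let $\mathcal V\subset L^2(G)$ be the subspace constructed above. Right translation by $\exp(tZ)$ acts on $\mathcal V$ as multiplication by $e^{it}$. Endow $G':=G\times\SU(2)$ with the product of $g_\varepsilon$ and a bi-invariant metric. The circle
\[
C:=\{(\exp(tZ),d_t):t\in\R\},\qquad d_t:=\operatorname{diag}(e^{it},e^{-it}),
\]
acts freely and isometrically on $G'$ from the right, because $Z$ is central. The quotient $M:=G'/C$ is a homogeneous Riemannian manifold. It is diffeomorphic to $\R^8\times(S^3)^3$, since $C$ acts simply transitively on the circle factor of $E_\theta\cong\R^8\times S^1$.

The orbits of $C$ are integral curves of a Killing field of constant length, so they are closed geodesics of equal length. Hence the Laplacian of $M$ is unitarily equivalent to the restriction of the Laplacian of $G'$ to $C$-invariant functions. Choose a non-zero matrix coefficient $f$ of the standard representation of $\SU(2)$ with $f(gd_t)=e^{-it}f(g)$. It is an eigenfunction of the Laplacian of $\SU(2)$. The space $\mathcal V\otimes f$ consists of $C$-invariant functions, it reduces the Laplacian, and the spectrum on it is purely singular continuous. \qed

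\begin{remark}
In case (a), the Cantor set is embedded in the absolutely continuous spectrum. To see this, induce from the character that agrees with $\chi$ on $\C^2$ and is trivial on $\exp(\R Z)$, and let $K\times K$ act trivially. The resulting representation is again contained in the regular one. By Lemma \ref{summand}, it yields the summand $2+\sum_j(D_{x_j}^2+D_{s_j}^2+e^{2s_j})$, whose spectrum is absolutely continuous and equal to $[2,+\infty)$.
\end{remark}

\begin{remark}
Proposition \ref{band} also applies with $\mathcal K=\mathcal L$, that is, to the Landau Hamiltonian $\Pi_1^2+\Pi_2^2+\varepsilon(\cos x_1+\cos x_2)$ on $\R^2$. For every irrational $\theta$ and all small $\varepsilon>0$, its lowest Landau band is therefore a Cantor set of measure zero, carrying purely singular continuous spectrum.
\end{remark}

\end{document}
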